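\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Sp}{\mathbb S}
\newcommand{\B}{\mathcal B}
\newcommand{\PP}{\mathcal P}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1:} (\emph{#2})}

\begin{document}

\title[Non-uniqueness for the MKG equation]{Non-uniqueness for the
Maxwell-Klein-Gordon equation in $3+1$ dimensions. Small critical data.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a continuum of gauge inequivalent solutions of the
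Maxwell-Klein-Gordon equation on $\R^{3+1}$ with the same explicit
initial data. For any $q>2$, the data can be taken arbitrarily small in
the scale invariant space $\dot B^{1/2}_{2,q}\times\dot B^{-1/2}_{2,q}$.
Each solution is continuous in time with values in this space, and is a
strong limit of smooth solutions. The cause is an instability of weak
scalar waves which is driven by electromagnetic memory.
\end{abstract}

\maketitle

\section{Introduction}

Equip $\R^{n+1}$ with the metric $\operatorname{diag}(-1,1,\dots,1)$. For
a real one-form $A$ and a complex function $\phi$, put $F=dA$ and
$D_\alpha=\partial_\alpha+iA_\alpha$. The massless
\emph{Maxwell-Klein-Gordon system} (MKG) is
\begin{equation}\label{MKG}
 \partial^\beta F_{\beta\alpha}=\Im(\bar\phi D_\alpha\phi),\qquad
 D^\alpha D_\alpha\phi=0 .
\end{equation}
It is preserved by the gauge transformations
$(A,\phi)\mapsto(A-d\gamma,e^{i\gamma}\phi)$, which leave $F$ unchanged.
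It is also preserved by the scaling
$(A,\phi)(t,x)\mapsto\mu(A,\phi)(\mu t,\mu x)$, for which the critical
Sobolev exponent is $\frac n2-1$.

Krieger, Sterbenz and Tataru \cite{KST} proved that small critical data
in dimension $n=4$ have global solutions, and that the solution map
extends continuously from smooth data to a ball of the critical space.
They left open whether anything of this kind is true for $n=3$. We show
that for $n=3$ even uniqueness fails in each of the scale invariant spaces
\[
 \B_q=\dot B^{\frac12}_{2,q}(\R^3)\times\dot B^{-\frac12}_{2,q}(\R^3),
 \qquad 2<q\le\infty .
\]
Note that $\B_2=\dot H^{1/2}\times\dot H^{-1/2}$. We write
$U[t]=(U(t),\partial_tU(t))$, and we fix a smooth function $\zeta$ equal
to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

\begin{theorem}\label{t:main}
There is a constant $\lambda>0$ such that the following holds for every
$0<r_0<\frac14$. Consider the data
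\begin{equation}\label{data}
 A[0]=0,\qquad
 \phi(0,x)=\frac{\lambda\,x_3\,\zeta(|x|/r_0)}{|x|^2\sqrt{\log(1/|x|)}},
 \qquad \partial_t\phi(0,x)=0 .
\end{equation}

a) For each $q>2$ we have
$\|\phi[0]\|_{\B_q}\lesssim_q(\log\frac1{r_0})^{\frac1q-\frac12}$.

b) There are $t_0>0$ and solutions $(A^\eta,\phi^\eta)$,
$0\le\eta\le1$, of \eqref{MKG} on $[0,t_0]\times\R^3$ with the data
\eqref{data}, such that
\[
 (A^\eta,\phi^\eta)[t]\in C([0,t_0];\B_q)\qquad\text{for all }q>2 .
\]
They are $C^2$ off the light cone $|x|=t$, all nonlinear terms in
\eqref{MKG} are integrable functions, and the equations hold in the sense
of distributions. We have $F^0=0$. If $\eta\ne\eta'$, then
$F^\eta-F^{\eta'}$ does not vanish identically in any neighborhood of the
origin.

c) Each $(A^\eta,\phi^\eta)$ is the limit, in $C([0,t_0];\B_q)$ for all
$q>2$, of a sequence of smooth solutions of \eqref{MKG} with compactly
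supported data.
\end{theorem}

The solution with $\eta=0$ is a real free wave, which carries no current.
The others create an electromagnetic field at the origin. Since the
curvatures differ, no choice of gauge restores uniqueness. By part (c),
neither does restricting to limits of smooth solutions. In the Coulomb
gauge used in \cite{KST} this has the following consequence.

\begin{corollary}\label{c:cont}
Let $q>2$ and $t_1>0$. Consider the map which sends smooth finite energy
Coulomb data $(A_x,\phi)[0]$ on $\R^3$ to the curvature
$F\in\mathcal D'((0,t_1)\times\R^3)$ of the solution. There is no ball
about the origin in $\B_q$ on which it has a continuous extension to the
closure of these data.
\end{corollary}

Because the supports are compact, Theorem~\ref{t:main} also gives
non-uniqueness for small data in $H^s\times H^{s-1}$ for every
$s<\frac12$. We do not settle the endpoint $q=2$. The data \eqref{data}
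miss it by an iterated logarithm, in the sense that
\[
 \int\frac{|\xi|}{(\log\log(10+|\xi|))^{\sigma}}\,
 |\hat\phi(0,\xi)|^2\,d\xi<\infty\qquad\text{for all }\sigma>1 .
\]

We next recall earlier work. In three dimensions, smooth solutions are
global by Eardley and Moncrief \cite{EM}. Finite energy solutions are
global by Klainerman and Machedon \cite{KM}, and unique by Masmoudi and
Nakanishi \cite{MN}. Local well-posedness was lowered to $s>\frac34$ by
Cuccagna \cite{Cu} and to $s>\frac12$ by Machedon and Sterbenz \cite{MS}.
Thus the Sobolev range in which we obtain non-uniqueness is optimal up to
the endpoint. Keel, Roy and Tao \cite{KRT} constructed global solutions
below the energy space. At the critical regularity, small data theories
were built by Rodnianski and Tao \cite{RT} for $n\ge6$ and in \cite{KST}
for $n=4$. The large data problem for $n=4$ was then solved by Oh and
Tataru \cite{OT} and by Krieger and L\"uhrmann \cite{KL}. We know of no
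published non-uniqueness result for MKG at critical regularity.

The idea of deriving non-uniqueness from the instability of a forward
self-similar solution is due to Jia and \v Sver\'ak \cite{JS}. It was
carried out for forced fluid equations by Vishik \cite{Vi} and by
Albritton, Bru\'e and Colombo \cite{ABC}. In those problems the
self-similar solution has to be large. For semilinear wave equations,
small self-similar data are also treated by a well-posedness theory in
Besov spaces; see Planchon \cite{Pl}. The new point here is an instability
which is present at arbitrarily small amplitude.

To describe it, view the forward light cone as conformal to
$\R\times\HH^3$, where $\HH^3$ is hyperbolic space. The time variable
$\tau$ is the logarithm of the scale, and the origin is at
$\tau=-\infty$. The free wave with data \eqref{data} becomes approximately
$\epsilon(\tau)f(y)$, where $f$ is a fixed profile and
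$\epsilon^2=\lambda^2/|\tau|$. A localized current acting for a finite
time leaves behind a nonzero static potential $d\chi$, with $\chi$
harmonic on $\HH^3$. This is the electromagnetic memory effect \cite{BG},
and such $\chi$ are the large gauge transformations of the physics
literature \cite{CL}. On $\HH^n$ the spectrum of the Hodge Laplacian on
coexact one-forms starts at $(n-3)^2/4$ \cite{Do}, so the zero energy
threshold behind this effect is specific to $n=3$.

Since $\chi$ does not decay, the potential $d\chi$ induces a current of
size $\epsilon^2$ in the scalar wave, and this current adds to the memory.
The resulting feedback is
\[
 Y'=\epsilon^2KY
\]
for a compact self-adjoint operator $K$ on the space of memories. An
explicit computation shows that $K$ has a positive eigenvalue $\kappa$.
The total amplification $\exp(\kappa\int\epsilon^2d\tau)$ is infinite
precisely when the dyadic amplitudes of the data are not square summable.
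This explains the condition $q>2$.

We seed the instability by a small external current near $\tau=-j$, and
then let $j\to\infty$. This yields the solutions and their smooth
approximations at the same time. The nonlinear argument occupies
Sections~\ref{s:non} and \ref{s:mink}. The linear facts it uses are proved
in Sections~\ref{s:decay} and \ref{s:inst}.

\section{Technical preliminaries}

\subsection{Hyperbolic coordinates}
Let $r=|x|$. In the cone $t>r$ we write
\[
 (t,x)=e^\tau y,\qquad y=(\cosh s,\ \hat y\sinh s)\in\HH^3,\quad
 \hat y\in\Sp^2,\qquad z=\hat y_3 .
\]
From now on $\nabla$, $\Delta$, $d$ and $\delta=-\dv$ act on $\HH^3$,
unless stated otherwise. We set
\[
 L_0=-\Delta-1,\qquad \Delta_H=\delta d+d\delta,\qquad
 \PP=I-d(\delta d)^{-1}\delta .
\]
Recall that $L_0\ge0$ on functions, so that $\Delta$ is invertible on
$L^2$. The Hodge Laplacian $\Delta_H\ge0$ acts on one-forms, and $\PP$ is
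the orthogonal projection onto divergence free forms.

Write $\phi=e^{-\tau}u$, and write the connection as $a\,d\tau+A$ with $A$
tangent to $\HH^3$. Put
\[
 J_0=\Im(\bar uu_\tau)+|u|^2a,\qquad J=\Im(\bar u\,du)+|u|^2A .
\]
The system \eqref{MKG} is conformally invariant for $n=3$. Add to it an
external current with $\partial_\tau J_0^e=-\delta J^e$. In the gauge
$\delta A=0$ it then reads
\begin{subequations}\label{sys}
\begin{align}
 A_{\tau\tau}+\Delta_HA&=-\PP(J+J^e),\label{sysA}\\
 u_{\tau\tau}+L_0u&=2iA\cdot du-2iau_\tau-ia_\tau u+(a^2-|A|^2)u,
   \label{sysu}\\
 \Delta a&=J_0+J^e_0,\label{sysa}\\
 \Delta a_\tau&=-\delta(J+J^e).\label{sysat}
\end{align}
\end{subequations}

\subsection{The free wave}
Let $k(\tau)=\lambda|\tau|^{-1/2}\zeta(e^\tau/r_0)$, so that
$\phi(0,x)=x_3r^{-2}k(\log r)$. We also use the truncations
\[
 k_j(\tau)=k(\tau)\big(1-\zeta(e^{\tau+5j})\big),\qquad k_\infty=k .
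\]
Let $\phi_j^{\rm free}$ be the free wave with data
$(x_3r^{-2}k_j(\log r),0)$. It is smooth if $j<\infty$.

The part of $\phi(0)$ in the shell $r\approx2^{-l}$ is a rescaled bump
function. Its component at frequency $2^i$ has $\dot H^{1/2}$ norm
$O(2^{-|i-l|}l^{-1/2})$. Summing in $l$ proves Theorem~\ref{t:main}(a) and
the logarithmic bound stated after Corollary~\ref{c:cont}. It also shows
that
\begin{equation}\label{freeconv}
 \phi^{\rm free}_j[t]\to\phi^{\rm free}_\infty[t]
 \quad\text{in }C([0,1];\B_q),\qquad q>2 .
\end{equation}

To compute $\phi_j^{\rm free}$, choose $\Psi$ with
$\Psi'(r)=k_j(\log r)/r$, and let $H(\sigma)=\sigma\Psi(|\sigma|)$. Then
\[
 \phi^{\rm free}_j=\partial_{x_3}\frac{H(t+r)-H(t-r)}{2r},\qquad
 H''(\sigma)=\frac{(k_j+k_j')(\log\sigma)}{\sigma}\quad(\sigma>0).
\]
Inside the cone the first quotient equals
$\frac1{4\pi}\int_{\Sp^2}H'(t-x\cdot\omega)\,d\omega$. Set
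$b(y,\omega)=\log(\cosh s-\hat y\cdot\omega\sinh s)$. Then
$u_0=e^\tau\phi_j^{\rm free}$ is given by
\begin{equation}\label{u0}
 u_0=-\frac1{4\pi}\int_{\Sp^2}\omega_3\,e^{-b}\,(k_j+k_j')(\tau+b)\,d\omega .
\end{equation}
We compare it with $\epsilon(\tau)f(y)$, where
\begin{equation}\label{f}
 \epsilon(\tau)=-\lambda|\tau|^{-\frac12},\qquad
 f=\frac1{4\pi}\int_{\Sp^2}\omega_3e^{-b}\,d\omega
  =\frac{s\coth s-1}{\sinh s}\,z .
\end{equation}
Let $\Omega$ denote Lie derivatives along the generators of rotations.
Implicit constants below may depend on $\lambda$ and $r_0$, but not on
$j$.

\begin{lemma}\label{l:free}
For all $i,\alpha,l$ we have
\begin{equation}\label{free1}
 |\nabla^i\Omega^\alpha f|+|\nabla^i\Omega^\alpha\partial_\tau^lu_0|
 \lesssim\la s\ra e^{-s}.
\end{equation}
If $-2j\le\tau\le2\log r_0$, then
\begin{equation}\label{free2}
 |\nabla^i\Omega^\alpha(u_0-\epsilon f)|
 +|\nabla^i\Omega^\alpha\partial_\tau u_0|
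 \lesssim|\tau|^{-\frac32}\la s\ra^3e^{-s}.
\end{equation}
\end{lemma}

\begin{proof}
We have $|b|\le s$, $|\nabla b|=1$ and
$\nabla^2b=g_{\HH^3}-db\otimes db$. So all derivatives of $b$ of positive
order are bounded. By rotation invariance, $\Omega$ can be moved onto the
factor $\omega_3$ in \eqref{u0} and \eqref{f}. Since
$\int e^{-b}d\omega=4\pi s/\sinh s$, this gives \eqref{free1}.

The bound \eqref{free1} implies \eqref{free2} when $s\ge|\tau|/2$. When
$s\le|\tau|/2$, the argument $\tau+b$ lies in $[3\tau/2,\tau/2]$, where
$k_j=-\epsilon$. Hence
$-(k_j+k_j')(\tau+b)=\epsilon(\tau)+O(\la s\ra|\tau|^{-3/2})$, and the
derivatives of this expression are $O(|\tau|^{-3/2})$.
\end{proof}

\section{Function spaces}

For functions and one-forms on $\HH^3$ we use the Hilbert spaces $X^k$,
$0\le k\le10$, with norms
\[
 \|Z\|_k^2=\sum_{|\alpha|\le10}\|\Omega^\alpha Z\|^2_{H^k(\HH^3)} .
\]
For $k\ge2$ they are algebras. The Sobolev inequalities in $s$ and on
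$\Sp^2$ give
\begin{equation}\label{sob}
 |\nabla^i\Omega^\alpha Z|\lesssim e^{-s}\|Z\|_k,\qquad
 i\le k-2,\quad|\alpha|\le8 .
\end{equation}

The $H^k$ norm is equivalent to the $L^2$ norm of $(1+L_0)^{k/2}Z$,
respectively $(1+\Delta_H)^{k/2}Z$, and both operators commute with
$\Omega$. Hence $\PP$ is bounded on $X^k$, while $\Delta^{-1}$ and
$\Delta^{-1}\delta$ gain two derivatives and one derivative. For the same
reason the propagators
\[
 S_0(t)=\frac{\sin(t\sqrt{L_0})}{\sqrt{L_0}},\qquad
 S(t)=\frac{\sin(t\sqrt{\Delta_H})}{\sqrt{\Delta_H}}\,\PP
\]
satisfy, for $t\ge0$ and $1\le k\le10$,
\begin{equation}\label{energy}
 \|S_0(t)\|_{X^{k-1}\to X^k}+\|S(t)\|_{X^{k-1}\to X^k}\lesssim1+t .
\end{equation}
Their time derivatives are uniformly bounded on each $X^k$.

Localized quantities are measured with the weight
\[
 W=(\cosh s)^{-\frac14}.
\]
By Lemma~\ref{l:free}, the following functions and their gradients act as
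multipliers on every $X^k$, with the indicated norms:
\begin{equation}\label{mult}
 W^{-2}f=O(1),\qquad W^{-2}u_0=O(|\tau|^{-\frac12}),\qquad
 W^{-2}(u_0-\epsilon f),\ W^{-2}\partial_\tau u_0=O(|\tau|^{-\frac32}).
\end{equation}

\section{Decomposing the nonlinearity; statement and use of the linear
estimates}\label{s:non}

\subsection{The linear estimates}
Locally the scalar propagator decays, whereas the Maxwell propagator
converges to a nonzero limit.

\begin{proposition}[Local decay and memory]\label{p:decay}
There is $c>0$ such that, in the operator norm of each $X^k$,
\begin{align}
 \|WS_0(t)W\|+\|WS_0'(t)W\|&\lesssim e^{-ct},\label{dec0}\\
 \|WS(t)W-\Pi\|&\lesssim e^{-ct}.\label{dec1}
\end{align}
The operator $\Pi$ is nonnegative and compact on $L^2$, and it commutes
with rotations. Its square root is bounded from $L^2$ to $H^{10}$ and from
$X^0$ to $X^{10}$. Every element of the range of $\Pi^{1/2}$ has the form
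$WC$ with $\delta C=0$.
\end{proposition}

Define
\begin{equation}\label{BK}
\begin{gathered}
 G=\int_0^\infty WS_0(t)W\,dt,\qquad \xi=W^{-2}df,\\
 BZ=W^{-2}f^2Z-4\,\xi\,G(\xi\cdot Z),\qquad K=-\Pi^{\frac12}B\,\Pi^{\frac12}.
\end{gathered}
\end{equation}
The operator $B$ is symmetric on $L^2$ and bounded on each $X^k$. So $K$
is compact and self-adjoint on $L^2$. It does not depend on $\lambda$ or
$r_0$.

\begin{theorem}[Instability]\label{t:inst}
The top $\kappa$ of the spectrum of $K$ is a positive eigenvalue, and
\begin{equation}\label{semi}
 \|e^{tK}\|_{X^0\to X^0}\lesssim e^{\kappa t},\qquad t\ge0 .
\end{equation}
\end{theorem}

\subsection{The seeded solutions}
We now fix $\lambda$ by $\kappa\lambda^2=20$, and set
\[
 m(\tau)=|\tau|^{-20},\qquad\text{so that}\qquad m'=\kappa\epsilon^2m .
\]
If $Y$ is an eigenvector of $K$ with eigenvalue $\kappa$, then
$\Pi^{1/2}Y\ne0$. We can therefore choose a one-form
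$J_*\in C_c^\infty(\HH^3)$ such that
\[
 Y_*=\Pi^{\frac12}W^{-1}J_*
\]
has a nonzero orthogonal projection $Y_\infty$ onto $\ker(K-\kappa)$.

Fix $\varphi\in C_c^\infty(1,2)$ with $20\int\varphi(\sigma)\,d\sigma/\sigma=1$.
For $\eta\in[0,1]$ and an integer $j$ we take the conserved external
current
\[
 J^e=-\theta'J_*,\qquad J^e_0=\theta\,\delta J_*,\qquad
 \theta(\tau)=\eta\,m(\tau)\,\varphi(|\tau|/j).
\]
Direct estimation and one integration by parts give
\begin{equation}\label{theta}
 |\theta|+|\tau\theta'|\lesssim m,\qquad
 \int\frac{|\theta'|}{m}\,d\tau\lesssim1,\qquad
 \int\frac{\theta'}{m}\,d\tau=\eta .
\end{equation}
The solution of $Y'=\epsilon^2KY+\theta'Y_*$ which vanishes for
$\tau\le-2j$ is
\[
 Y_j(\tau)=m(\tau)\int_{-\infty}^\tau
 \Big(\frac{|\sigma|}{|\tau|}\Big)^{\lambda^2(K-\kappa)}Y_*\,
 \frac{\theta'(\sigma)}{m(\sigma)}\,d\sigma .
\]
By \eqref{semi}, \eqref{theta} and the spectral theorem,
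\begin{equation}\label{Yj}
 \|Y_j(\tau)\|_0\lesssim m(\tau),\qquad
 \lim_{j\to\infty}Y_j(\tau)=\eta\,m(\tau)Y_\infty\quad\text{in }L^2 .
\end{equation}

We write $u=u_0+v$ and $w=\Im v$, where $u_0$ is given by \eqref{u0}.

\begin{proposition}\label{p:non}
There is $T>0$ such that, for all $j>T$ and $\eta\in[0,1]$, the system
\eqref{sys} has a smooth solution on $\tau\le-T$ with $(a,A,v)=0$ for
$\tau\le-2j$. It satisfies
\begin{equation}\label{global}
 \|(A,v)\|_{10}+\|(A_\tau,v_\tau)\|_9\le|\tau|^2m,\qquad
 \|a\|_{10}+\|a_\tau\|_{10}\lesssim m .
\end{equation}
Moreover, with errors measured in $X^{10}$,
\begin{equation}\label{asym}
 WA=\Pi^{\frac12}Y_j+O(|\tau|^{-\frac34}m),\qquad
 Ww=2\epsilon\,G(\xi\cdot\Pi^{\frac12}Y_j)+O(|\tau|^{-\frac54}m).
\end{equation}
All constants are independent of $j$ and $\eta$.
\end{proposition}

\begin{proof}
We start with local solvability. For large $T$ and small $v$, the function
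$|u|^2$ is a small multiplier, so \eqref{sysa} determines $a\in X^{10}$.
Let $\dot a\in X^{10}$ be the solution of
$\Delta\dot a=-\delta(J+J^e)$, and use it in place of $a_\tau$ in
\eqref{sysu}. Then \eqref{sysA} and \eqref{sysu} form a semilinear wave
system for $(A,v)$, with a locally Lipschitz nonlinearity from
$X^{10}\times X^9$ to $X^9$. It has a local solution, which continues and
stays smooth as long as it is small in this norm.

From \eqref{sysu} we get
$\partial_\tau J_0=-\delta J+|u|^2(a_\tau-\dot a)$. Differentiating
\eqref{sysa} then gives $(-\Delta+|u|^2)(a_\tau-\dot a)=0$. Thus
$\dot a=a_\tau$, and we have solved \eqref{sys}.

It remains to prove a priori bounds. Let $\mathcal E$ be the left side of
the first inequality in \eqref{global}, and let
\[
 \alpha=\|WA\|_{10},\qquad\beta=\|Ww\|_{10}+\|Ww_\tau\|_9 .
\]
On an interval $[-2j,\tau_1]$ with $\tau_1\le-T$, we make the bootstrap
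assumptions
\begin{equation}\label{boot}
 \alpha\le|\tau|^{\frac14}m,\qquad\beta\le m,\qquad
 \mathcal E\le|\tau|^2m .
\end{equation}
Note that $\mathcal E^2\le|\tau|^{-16}m$. We will repeatedly use the
following facts. For $\nu\ge-2$ the function $|\tau|^{-\nu}m$ is
increasing, so its size is preserved by convolution with $e^{-ct}$,
$t\ge0$. Each integration from $-\infty$ costs one factor of $|\tau|$.

\step{1}{The elliptic equations}
Since $u_0$ is real,
\begin{equation}\label{currents}
\begin{split}
 J_0&=u_0w_\tau-w\,\partial_\tau u_0+\Im(\bar vv_\tau)+|u|^2a,\\
 J&=u_0\,dw-w\,du_0+u_0^2A+N_A,
\end{split}
\end{equation}
where $N_A=\Im(\bar v\,dv)+(|u|^2-u_0^2)A$. Apply \eqref{mult} to
\eqref{sysa} and \eqref{sysat}, and absorb the term $|u|^2a$. This gives
\begin{equation}\label{abounds}
 \|a\|_{10}\lesssim m,\qquad
 \|a_\tau\|_{10}\lesssim|\tau|^{-\frac12}\beta+|\tau|^{-\frac34}m .
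\end{equation}

\step{2}{The hyperbolic equations}
We have $\PP\,d(u_0w)=0$. So the wave equations take the form
\begin{align*}
 A_{\tau\tau}+\Delta_HA&=\PP(W\mathcal J-N_A),&
 \mathcal J&=W^{-1}(2w\,du_0-u_0^2A+\theta'J_*),\\
 v_{\tau\tau}+L_0v&=iWg+N_v,&
 g&=W^{-1}(2A\cdot du_0-2a\,\partial_\tau u_0-a_\tau u_0),
\end{align*}
where $N_v=2iA\cdot dv-2iav_\tau-ia_\tau v+(a^2-|A|^2)u$. The algebra
property gives
\[
 \|N_A\|_9+\|N_v\|_9\lesssim|\tau|^{-16}m .
\]
By \eqref{energy}, these two terms contribute $O(|\tau|^{-14}m)$ to
$(A,v)$ in $X^{10}$ and to $(A_\tau,v_\tau)$ in $X^9$. This is negligible
everywhere below.

By \eqref{mult}, \eqref{boot} and \eqref{abounds} we have
$\|g\|_{10}\lesssim|\tau|^{-1/4}m$. Duhamel's formula and \eqref{dec0}
give
\begin{equation}\label{beta}
 \beta\lesssim|\tau|^{-\frac14}m .
\end{equation}
Consequently
\begin{equation}\label{Jbound}
 \|a_\tau\|_{10}+\|\mathcal J\|_{10}\lesssim|\tau|^{-\frac34}m .
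\end{equation}
The bound \eqref{energy} then yields
\begin{equation}\label{Ebound}
 \mathcal E\lesssim|\tau|^{\frac74}m .
\end{equation}

\step{3}{Reduction to the memory}
Define
\[
 Y(\tau)=\Pi^{\frac12}\int_{-\infty}^\tau\mathcal J(\sigma)\,d\sigma .
\]
Duhamel's formula, \eqref{dec1} and \eqref{Jbound} show that, in $X^{10}$,
\begin{equation}\label{AY}
 WA=\Pi^{\frac12}Y+O(|\tau|^{-\frac34}m),\qquad
 \Pi^{\frac12}Y'=O(|\tau|^{-\frac34}m).
\end{equation}
In particular $\Pi^{1/2}Y=O(|\tau|^{1/4}m)$. Using \eqref{mult},
\eqref{abounds} and \eqref{Jbound} again, we find
\[
 g=2\epsilon\,\xi\cdot\Pi^{\frac12}Y+O(|\tau|^{-\frac54}m),\qquad
 \partial_\tau(\epsilon\,\Pi^{\frac12}Y)=O(|\tau|^{-\frac54}m).
\]
In Duhamel's formula for $Ww(\tau)$, replace $\epsilon\Pi^{1/2}Y$ by its
value at time $\tau$. The error at time $\sigma$ is
$O((\tau-\sigma)|\tau|^{-5/4}m(\tau))$, and the kernel decays
exponentially by \eqref{dec0}. Therefore
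\begin{equation}\label{wY}
 Ww=2\epsilon\,G(\xi\cdot\Pi^{\frac12}Y)+O(|\tau|^{-\frac54}m).
\end{equation}

\step{4}{The equation for the memory}
Insert \eqref{AY} and \eqref{wY} into the definition of $\mathcal J$. By
\eqref{mult} and \eqref{BK},
\[
 \mathcal J=-\epsilon^2B\,\Pi^{\frac12}Y+\theta'W^{-1}J_*
 +O(|\tau|^{-\frac74}m).
\]
Applying $\Pi^{1/2}$, we obtain in $X^0$
\[
 Y'=\epsilon^2KY+\theta'Y_*+O(|\tau|^{-\frac74}m).
\]
By \eqref{semi}, the propagator of $Y'=\epsilon^2KY$ from $\sigma$ to
$\tau$ has norm $O(m(\tau)/m(\sigma))$. Hence
\begin{equation}\label{YYj}
 \|Y-Y_j\|_0\lesssim m(\tau)\int_{-\infty}^\tau|\sigma|^{-\frac74}d\sigma
 \lesssim|\tau|^{-\frac34}m .
\end{equation}

By \eqref{Yj} and \eqref{AY}, this gives $\alpha\lesssim m$. Together with
\eqref{beta} and \eqref{Ebound}, it improves all three bounds in
\eqref{boot} when $T$ is large. So the solution exists up to $\tau=-T$ and
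satisfies \eqref{global}. Finally, \eqref{asym} follows from \eqref{AY},
\eqref{wY} and \eqref{YYj}.
\end{proof}

\section{Return to Minkowski space and passage to the limit}\label{s:mink}

Here we deduce Theorem~\ref{t:main}(b),(c) and Corollary~\ref{c:cont} from
Proposition~\ref{p:non}. Fix $t_0$ with $2t_0<\min(e^{-T},\frac12)$. The
region $\tau<-T$ contains the part of the open cone where $t\le2t_0$.

\step{1}{A change of gauge}
Let $\gamma=\int_{-\infty}^\tau a$, and put
\[
 \tilde A=A-d\gamma,\qquad\tilde v=e^{i\gamma}u-u_0 .
\]
In this gauge the $d\tau$ component of the connection is zero. Also
$(\tilde A,\tilde v)=0$ for $\tau\le-2j$. By finite speed of propagation
in the temporal gauge, $(\tilde A,\tilde v)$ vanishes outside the causal
future of the support of the external current.

That support is a compact subset of the open cone. It lies in
$\{t\le t_j\}$, where $t_j=Ce^{-j}$. Let $U_j$ denote the collection
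formed by the Cartesian components $\tilde A_\mu$ and by
$\psi=e^{-\tau}\tilde v$, extended by zero outside the cone. Then
\begin{equation}\label{smoothsol}
 (\tilde A_\mu,\ \phi_j^{\rm free}+\psi)
\end{equation}
is a smooth solution of the unforced system \eqref{MKG} on
$[t_j,2t_0]\times\R^3$, with compact support in $x$.

\step{2}{Bounds up to the light cone}
We claim that, uniformly in $j$, for $r<t\le2t_0$,
\begin{equation}\label{cone}
 |U_j|+|\partial_\tau U_j|+(t-r)|\partial_{t,x}U_j|
 \lesssim t^{-1}|\log(t-r)|^{-15}.
\end{equation}

By \eqref{global} we have $\|\gamma\|_{10}\lesssim|\tau|m$. So
\eqref{sob} shows that $\tilde A$ and $\tilde v$ are
$O(e^{-s}|\tau|^2m)$. The same is true after applying up to two of the
operators $\nabla,\Omega$, and at most one $\partial_\tau$.

For $s\ge1$ we need a better bound for the radial component. Write
$\tilde A=\tilde A_s\,ds+\sinh s\,\hat A$, with $\hat A$ a one-form on the
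unit sphere. By \eqref{sysa}, $\delta\tilde A_\tau=J_0+J_0^e$. By
\eqref{currents}, \eqref{free1} and \eqref{sob}, this is
$O(\la s\ra e^{-2s}|\tau|^2m)$. Integrating in $\tau$ gives
$\delta\tilde A=O(\la s\ra e^{-2s}|\tau|^3m)$. Now integrate in $s$ the
identity
\[
 \partial_s(\sinh^2s\,\tilde A_s)
 =-\sinh^2s\,\delta\tilde A-\sinh s\,\dv_{\Sp^2}\hat A .
\]
The same argument applies after one derivative $\partial_\tau$ or
$\Omega$. We obtain
\[
 |\tilde A_s|+|\partial_s\tilde A_s|+|\partial_\tau\tilde A_s|
 +|\Omega\tilde A_s|\lesssim\la s\ra^2e^{-2s}|\tau|^3m .
\]

We have $ds=e^{-2\tau}(t\,dr-r\,dt)$ and $e^{-\tau}=t^{-1}\cosh s$. So
for $s\ge1$ each component of $tU_j$ is a combination of
$\cosh^2s\,\tilde A_s$, $\cosh s\,\hat A$ and $\cosh s\,\tilde v$. The
coefficients are smooth functions of $(s,\hat y)$ which are bounded
together with their derivatives. It follows that
\[
 |U_j|+|\partial_\tau U_j|+|\partial_sU_j|+|\Omega U_j|
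 \lesssim t^{-1}\la s\ra^2|\tau|^3m .
\]
For $s\ge1$ the left side controls $(t-r)|\partial_{t,x}U_j|$. For $s\le1$
the corresponding bound follows directly from the covariant estimates.
Since $t+r\le1$, we have $s\le|\tau|$ and
$|\tau|\ge\frac12|\log(t-r)|$. As $m=|\tau|^{-20}$, this proves
\eqref{cone}.

\step{3}{Convergence in $\B_q$}
By \eqref{global} and the equations, $U_j$ is bounded in $C^3$ on compact
subsets of the open cone in $\tau<-T$. Along a subsequence it converges in
$C^2_{\rm loc}$ there, to a limit $U$ which obeys \eqref{cone}.

Split $U_j=\sum_lU_{j,l}$ by a smooth dyadic partition of unity in
$t-r\approx2^{-l}$. Only terms with $2^{-l}\lesssim t$ are nonzero at time
$t$. By \eqref{cone},
\[
 \|U_{j,l}(t)\|_{L^2(\R^3)}\lesssim2^{-l/2}l^{-15},\qquad
 \|\partial_xU_{j,l}(t)\|_{L^2(\R^3)}\lesssim2^{l/2}l^{-15}.
\]
Hence $\|U_{j,l}(t)\|_{\dot B^{1/2}_{2,1}}\lesssim l^{-15}$. The same
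bound holds for $xU_{j,l}/t$.

For the time derivative we use $\partial_\tau=t\partial_t+x\cdot\partial_x$
to write
\[
 \partial_tU_{j,l}=t^{-1}(\partial_\tau+3)U_{j,l}-\dv_x(xU_{j,l}/t).
\]
The first term is $O(t^{-2}l^{-15})$ and is supported in $r\le t$.
Bernstein's inequality gives
$\|h\|_{\dot B^{-1/2}_{2,1}}\lesssim\|h\|_{L^1}^{1/3}\|h\|_{L^2}^{2/3}$.
We conclude that
\[
 \|U_{j,l}[t]\|_{\B_1}\lesssim l^{-15}.
\]
For fixed $l$, the functions $U_{j,l}$ are supported in a fixed compact
subset of the open cone, and they converge in the Lipschitz norm.
Therefore
\begin{equation}\label{Uconv}
 U_j[t]\to U[t]\quad\text{in }C([0,2t_0];\B_1),\qquad U[0]=0 .
\end{equation}

Let $(A^\eta,\phi^\eta)=(0,\phi^{\rm free}_\infty)+U$. It has the data
\eqref{data}. By \eqref{freeconv} and \eqref{Uconv}, the smooth solutions
\eqref{smoothsol}, translated in time by $t_j\to0$, converge to it in
$C([0,t_0];\B_q)$ for all $q>2$. This is part (c).

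The nonlinear terms of \eqref{MKG} vanish outside the cone, since there
the connection is zero and the scalar field is real. Inside the cone,
\eqref{free1} gives
\[
 |\phi_j^{\rm free}|+(t-r)|\partial_{t,x}\phi_j^{\rm free}|
 \lesssim t^{-1}|\log(t-r)| .
\]
Each nonlinear term contains a factor $U_j$ or $\partial U_j$. So it is
dominated by $t^{-2}(t-r)^{-1}|\log(t-r)|^{-13}$, which is integrable on
the cone. By dominated convergence, $(A^\eta,\phi^\eta)$ solves
\eqref{MKG} in the sense of distributions. For $\eta=0$ there is no
external current, so $U=0$ and $F^0=0$.

\step{4}{The solutions are distinct}
The one-form $J$ is gauge invariant. Off the light cone it is determined
by $F$ through Maxwell's equations. Put
\[
 A_\infty=W^{-1}\Pi^{\frac12}Y_\infty,\qquad
 w_\infty=2W^{-1}G(\xi\cdot WA_\infty),\qquad
 J_\infty=f\,dw_\infty-w_\infty df+f^2A_\infty .
\]
Insert \eqref{asym} in \eqref{currents}, and let $j\to\infty$ using
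\eqref{Yj}. The current of the limiting solution satisfies
\begin{equation}\label{Jlim}
 J^\eta=\lambda^2|\tau|^{-21}\big(\eta J_\infty+O(|\tau|^{-\frac34})\big)
 \qquad\text{as }\tau\to-\infty,
\end{equation}
uniformly on compact subsets of $\HH^3$.

We have $\delta A_\infty=0$, $WA_\infty\in L^2$ and
$W^{-1}fw_\infty\in H^1$. So $A_\infty$ is orthogonal to $d(fw_\infty)$,
and
\[
 \int J_\infty\cdot A_\infty
 =\int(f^2A_\infty-2w_\infty df)\cdot A_\infty
 =\la B\Pi^{\frac12}Y_\infty,\Pi^{\frac12}Y_\infty\ra
 =-\kappa\|Y_\infty\|_{L^2}^2\ne0 .
\]
Thus $J_\infty(y)\ne0$ for some $y$. If $\eta\ne\eta'$, then by
\eqref{Jlim} the currents differ at $e^\tau y$ for all sufficiently
negative $\tau$. So the curvatures differ in every neighborhood of the
origin. This completes the proof of Theorem~\ref{t:main}, given
Proposition~\ref{p:decay} and Theorem~\ref{t:inst}.

\begin{proof}[Proof of Corollary~\ref{c:cont}]
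Choose $r_0$ so that the data \eqref{data} lie in the given ball. Take the
smooth solutions of part (c) for $\eta=0$ and for $\eta=1$. They extend
globally by \cite{EM}. The transformation to the Coulomb gauge on $\R^3$
is given by $\gamma=\Delta_x^{-1}\dv_xA_x$. By \eqref{Uconv}, at the
initial time $(\gamma,\partial_t\gamma)\to0$ in
$\dot B^{3/2}_{2,1}\times\dot B^{1/2}_{2,1}$. We use the standard product
laws
\[
 \dot B^{\frac32}_{2,1}\cdot\dot B^{\pm\frac12}_{2,q}
 \subset\dot B^{\pm\frac12}_{2,q},\qquad
 \dot B^{\frac12}_{2,1}\cdot\dot B^{\frac12}_{2,q}
 \subset\dot B^{-\frac12}_{2,q}.
\]
They show that both sequences of Coulomb data converge to \eqref{data} in
$\B_q$. Near the origin their curvatures converge to $0$ and to
$F^1\ne0$, respectively.
\end{proof}

\section{Proof of the local decay estimates}\label{s:decay}

In this section we prove Proposition~\ref{p:decay}.

\step{1}{The Huygens principle}
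Kirchhoff's formula on $\HH^3$ is
\begin{equation}\label{kirch}
 S_0(t)h(y)=\frac1{4\pi\sinh t}\int_{\operatorname{dist}(y,y')=t}h\,dS(y').
\end{equation}
So if $h$ is supported in $s\le R$, then $S_0(t)h$ and $S_0'(t)h$ vanish
in the region $t>R+s$.

We claim that the same is true of
$C(t)=S'(t)h=\cos(t\sqrt{\Delta_H})\PP h$, for a smooth one-form $h$
supported in $s\le R$. This needs an argument, because $\PP h$ is not
compactly supported.

The pair $(\partial_tC,-\curl C)$ solves the source free Maxwell equations
on $\R\times\HH^3$. Its data $(0,-\curl h)$ are divergence free and
supported in $s\le R$. By conformal invariance it corresponds to a free
Maxwell field in Minkowski space, whose Cartesian components obey the
strong Huygens principle. Hence $\partial_tC=0$ and $dC=0$ for $t>R+s$.

In that region $C$ therefore agrees with a fixed one-form $C_\infty$ on
$\HH^3$, which is closed and divergence free. Also
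$\|C_\infty\|_{L^2}\le\|h\|_{L^2}$. Write $C_\infty=d\chi$ with $\chi$
harmonic. A spherical harmonic coefficient $\chi_l(s)$ of degree $l\ge1$
is regular at $s=0$ and satisfies
\[
 (\sinh^2s\,\chi_l')'=l(l+1)\chi_l .
\]
So $|\chi_l|$ is nondecreasing. Its contribution to $\|d\chi\|_{L^2}^2$ is
at least $l(l+1)\int_0^\infty\chi_l^2\,ds$, which forces $\chi_l=0$. The
radial part of $\chi$ is constant. Thus $C_\infty=0$, as claimed.

\step{2}{Weighted decay}
For $t\ge1$ let $\zeta_t=\zeta(8s/t)$. By Step 1,
\[
 \zeta_tS_0(t)\zeta_t=\zeta_tS_0'(t)\zeta_t=0,\qquad
 \zeta_tS'(t)\zeta_t=0 .
\]
Multiplication by $(1-\zeta_t)W$ has norm $O(e^{-t/32})$ on each $X^k$ and
on $L^2$. With \eqref{energy}, this proves \eqref{dec0} and
\[
 \|WS'(t)W\|\lesssim e^{-ct}.
\]
Integrating the last bound gives \eqref{dec1}, with
\begin{equation}\label{Pi}
 \Pi=\int_0^\infty W\cos(t\sqrt{\Delta_H})\PP W\,dt
 =\lim_{\nu\downarrow0}\ \nu\,W(\Delta_H+\nu^2)^{-1}\PP W .
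\end{equation}
The second formula comes from inserting $e^{-\nu t}$ in the integral. It
shows that $\Pi\ge0$.

Each $WS(t)W$ is compact on $L^2$ by Rellich's theorem. Hence so is the
norm limit $\Pi$. It clearly commutes with rotations, and therefore so
does $\Pi^{1/2}$.

\step{3}{The range of $\Pi^{1/2}$}
Let $h\in C_c^\infty$. By Step 1, on any fixed ball $S(t)Wh$ is
independent of $t$ for large $t$. It solves the wave equation and is
divergence free. So $C=W^{-1}\Pi h$ satisfies $\Delta_HC=0$ and
$\delta C=0$.

These equations persist for all $WC$ in the $L^2$ closure of the range of
$\Pi$, and this closure contains the range of $\Pi^{1/2}$. Interior
elliptic estimates on unit balls give
$\|WC\|_{H^{10}}\lesssim\|WC\|_{L^2}$. Thus $\Pi^{1/2}$ is bounded from
$L^2$ to $H^{10}$. Commuting with $\Omega$, it is bounded from $X^0$ to
$X^{10}$. \qed

\section{Proof of the instability}\label{s:inst}

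In this section we prove Theorem~\ref{t:inst}. We test $B$ on $Wd\chi$,
where
\[
 \chi=\Big(\coth s-\frac s{\sinh^2s}\Big)z .
\]
This function is smooth and harmonic on $\HH^3$. It satisfies
\[
 \chi=z+O(\la s\ra e^{-2s}),\qquad
 \partial_s\chi=O(\la s\ra e^{-2s}),\qquad|d\chi|\lesssim e^{-s}.
\]

\step{1}{$Wd\chi$ is in the range of $\Pi^{1/2}$}
For $0<\nu<1$ let $C_\nu=\PP(\zeta(\nu s)\,d\chi)$. Since
$|d\chi|\lesssim e^{-s}$,
\[
 \|dC_\nu\|_{L^2}^2+\nu^2\|C_\nu\|_{L^2}^2\lesssim\nu .
\]
Since $-\Delta\ge1$ and $\chi$ is harmonic,
\[
 \|C_\nu-\zeta(\nu s)\,d\chi\|_{L^2}\le\|\delta(\zeta(\nu s)\,d\chi)\|_{L^2}
 \lesssim\nu^{\frac12}.
\]
For $h\in L^2$, the Cauchy-Schwarz inequality gives
\[
 |\la Wh,C_\nu\ra|^2\le\la(\Delta_H+\nu^2)^{-1}\PP Wh,Wh\ra\,
 \big(\|dC_\nu\|_{L^2}^2+\nu^2\|C_\nu\|_{L^2}^2\big).
\]
Let $\nu\to0$ and use \eqref{Pi}. We obtain
$|\la h,Wd\chi\ra|\lesssim\|\Pi^{1/2}h\|_{L^2}$. By the Riesz
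representation theorem, there is $Y_1\in L^2$ with
\begin{equation}\label{Y1}
 Wd\chi=\Pi^{\frac12}Y_1 .
\end{equation}

\step{2}{The scalar response}
By \eqref{kirch}, $G=W\mathcal GW$, where $\mathcal G$ has the kernel
$(4\pi\sinh\operatorname{dist}(y,y'))^{-1}$. This kernel is a fundamental
solution of $L_0$. Set $w_1=2\mathcal G(df\cdot d\chi)$. Then
\begin{equation}\label{form}
 \la B\,Wd\chi,Wd\chi\ra=\int_{\HH^3}f^2|d\chi|^2-2w_1\,df\cdot d\chi .
\end{equation}

We have $df\cdot d\chi=O(\la s\ra^2e^{-3s})$. The kernel of $\mathcal G$
is positive, and on radial functions it acts by
\[
 \mathcal Gh(s)=\frac1{\sinh s}\int_0^\infty\min(s,s')\,h(s')\sinh s'\,ds' .
\]
Hence $w_1=O(e^{-s})$.

Since $L_0f=0$ and $\Delta\chi=0$, we have
$L_0(f\chi)=-2\,df\cdot d\chi$. So the function
\[
 h=w_1+f\chi
\]
is a smooth solution of $L_0h=0$. It contains only the spherical harmonics
$1$ and $P_2(z)=\frac12(3z^2-1)$. The regular solutions in these two
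sectors are the multiples of
\[
 \frac s{\sinh s}\qquad\text{and}\qquad\frac{Q(s)}{\sinh s}P_2(z),\qquad
 Q(s)=\frac{3\coth^2s-1}2\,s-\frac32\coth s .
\]

As $s\to\infty$ we have $\sinh s\,h=sz^2+O(1)$, and
$z^2=\frac13+\frac23P_2(z)$. This determines both coefficients:
\[
 \sinh s\,h=\tfrac13s+\tfrac23Q(s)P_2(z).
\]
Together with \eqref{f}, this gives
\begin{equation}\label{tails}
 \sinh s\,h=sz^2-P_2(z)+O(se^{-2s}),\qquad
 \sinh s\,f=(s-1)z+O(se^{-2s}).
\end{equation}
Both expansions may be differentiated in $s$.

\step{3}{The sign}
The vector field $f\nabla h-h\nabla f$ is divergence free. It equals
$f\nabla w_1-w_1\nabla f+f^2\nabla\chi$. Therefore
\[
 \dv\big[\chi(f\nabla h-h\nabla f)-fw_1\nabla\chi\big]
 =f^2|d\chi|^2-2w_1\,df\cdot d\chi .
\]
Integrate this identity over a ball of radius $s$, and let $s\to\infty$.
The flux of $fw_1\nabla\chi$ is $O(s^2e^{-2s})$. By \eqref{tails},
\[
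 \sinh^2s\,(f\,\partial_sh-h\,\partial_sf)\ \longrightarrow\
 z\,(P_2(z)-z^2)=\tfrac12z(z^2-1).
\]
Since $\chi\to z$, formula \eqref{form} becomes
\[
 \la B\,Wd\chi,Wd\chi\ra=\frac12\int_{\Sp^2}z^2(z^2-1)\,d\hat y
 =-\frac{4\pi}{15}.
\]
By \eqref{Y1}, $\la KY_1,Y_1\ra=\frac{4\pi}{15}>0$. As $K$ is compact and
self-adjoint, the top $\kappa$ of its spectrum is a positive eigenvalue.

\step{4}{The bound in $X^0$}
The operator $\Pi^{1/2}$ is compact on $L^2$ and commutes with rotations,
so it is compact on $X^0$. Hence $K$ is compact on $X^0$ as well.

Any nonzero point of its spectrum on $X^0$ is an eigenvalue. Because
$X^0\subset L^2$ and $K$ is self-adjoint on $L^2$, such an eigenvalue is
real, is at most $\kappa$, and has no Jordan block. So $X^0$ is the direct
sum of two invariant subspaces. The first is finite dimensional, and
$K=\kappa$ on it. On the second, the spectrum of $K$ lies in
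$(-\infty,\kappa)$. This gives \eqref{semi}. \qed

\begin{thebibliography}{99}

\bibitem{ABC} D.~Albritton, E.~Bru\'e and M.~Colombo, \emph{Non-uniqueness
of Leray solutions of the forced Navier-Stokes equations}, Ann. of Math.
196 (2022).

\bibitem{BG} L.~Bieri and D.~Garfinkle, \emph{An electromagnetic analogue
of gravitational wave memory}, Classical Quantum Gravity 30 (2013).

\bibitem{CL} M.~Campiglia and A.~Laddha, \emph{Asymptotic symmetries of
QED and Weinberg's soft photon theorem}, J. High Energy Phys. (2015).

\bibitem{Cu} S.~Cuccagna, \emph{On the local existence for the
Maxwell-Klein-Gordon system in $\R^{3+1}$}, Comm. Partial Differential
Equations 24 (1999).

\bibitem{Do} H.~Donnelly, \emph{The differential form spectrum of
hyperbolic space}, Manuscripta Math. 33 (1981).

\bibitem{EM} D.~Eardley and V.~Moncrief, \emph{The global existence of
Yang-Mills-Higgs fields in 4-dimensional Minkowski space I, II}, Comm.
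Math. Phys. 83 (1982).

\bibitem{JS} H.~Jia and V.~\v Sver\'ak, \emph{Are the incompressible 3d
Navier-Stokes equations locally ill-posed in the natural energy space?},
J. Funct. Anal. 268 (2015).

\bibitem{KRT} M.~Keel, T.~Roy and T.~Tao, \emph{Global well-posedness of
the Maxwell-Klein-Gordon equation below the energy norm}, Discrete Contin.
Dyn. Syst. 30 (2011).

\bibitem{KM} S.~Klainerman and M.~Machedon, \emph{On the
Maxwell-Klein-Gordon equation with finite energy}, Duke Math. J. 74
(1994).

\bibitem{KL} J.~Krieger and J.~L\"uhrmann, \emph{Concentration compactness
for the critical Maxwell-Klein-Gordon equation}, Ann. PDE 1 (2015);
arXiv:1503.09101.

\bibitem{KST} J.~Krieger, J.~Sterbenz and D.~Tataru, \emph{Global
well-posedness for the Maxwell-Klein-Gordon equation in $4+1$ dimensions:
small energy}, Duke Math. J. 164 (2015).

\bibitem{MS} M.~Machedon and J.~Sterbenz, \emph{Almost optimal local
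well-posedness for the $(3+1)$-dimensional Maxwell-Klein-Gordon
equations}, J. Amer. Math. Soc. 17 (2004).

\bibitem{MN} N.~Masmoudi and K.~Nakanishi, \emph{Uniqueness of finite
energy solutions for Maxwell-Dirac and Maxwell-Klein-Gordon equations},
Comm. Math. Phys. 243 (2003).

\bibitem{OT} S.-J.~Oh and D.~Tataru, \emph{Global well-posedness and
scattering of the $(4+1)$-dimensional Maxwell-Klein-Gordon equation},
Invent. Math. 205 (2016); arXiv:1503.01562.

\bibitem{Pl} F.~Planchon, \emph{Self-similar solutions and semi-linear
wave equations in Besov spaces}, J. Math. Pures Appl. 79 (2000).

\bibitem{RT} I.~Rodnianski and T.~Tao, \emph{Global regularity for the
Maxwell-Klein-Gordon equation with small critical Sobolev norm in high
dimensions}, Comm. Math. Phys. 251 (2004).

\bibitem{Vi} M.~Vishik, \emph{Instability and non-uniqueness in the Cauchy
problem for the Euler equations of an ideal incompressible fluid I, II},
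preprints (2018).

\end{thebibliography}

\end{document}
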